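\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb,amsmath}

\def\PP{\mathbb P}
\def\CC{\mathbb C}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\cO{\mathcal O}
\def\cI{\mathcal I}
\def\cN{\mathcal N}
\def\ch{{\rm ch}}
\def\Pic{{\rm Pic}\,}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-ups which are projective bundles]{Varieties of reductions, and the blow-ups of projective space which are projective bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The blow-up of a projected Severi variety is a $\PP^1$-bundle over its variety of reductions. We determine all the smooth subvarieties of complex projective space whose blow-up is a projective bundle. Earlier classifications restricted the base or the fibres and assumed Hartshorne's conjecture; ours is unconditional. It proves Peskine's conjecture on congruences of lines of order one. We also prove that for $k\ge 5$, no smooth variety has exactly one $k$-secant line through the general point of the ambient space.
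\end{abstract}

\maketitle

\section{Introduction}

\subsection{Preliminary: trisecant lines to Severi varieties}
Let $\overline X_a\subset\PP^{3a+1}$, $a=1,2,4,8$, be the isomorphic projection of the Severi variety of dimension $2a$. A single trisecant line to $\overline X_a$ passes through the general point of $\PP^{3a+1}$. Iliev and Manivel \cite{IM} showed that these lines are parametrized by a Fano manifold $Y_a$, the variety of reductions, and that the universal line over $Y_a$ is the blow-up of $\PP^{3a+1}$ along $\overline X_a$. They deduced the index, the Betti numbers and the degree of $Y_a$ from this double structure.

Two questions arise. For which smooth $X\subset\PP^N$ is the blow-up along $X$ a projective bundle? And does the series of trisecant lines continue with $k$-secant lines for large $k$?

\subsection{Earlier work}
Peskine \cite{Pes} attached a fundamental scheme to every irreducible Cohen--Macaulay congruence of lines of order one. The congruence consists of the $k$-secant lines to this scheme, and the universal line is its blow-up. When the fundamental scheme is smooth, he classified the cases $k\le 3$, gave two examples with $k=4$, and conjectured that there are no others \cite[Conjecture 4.11]{Pes}. He observed that Hartshorne's conjecture on complete intersections would leave only three numerical possibilities. In codimension two, De Poi \cite{dP} classified the smooth varieties of $\PP^N$ whose $(N-1)$-secant lines form an irreducible congruence of order one.

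For fibres of any dimension, examples were given by Ray \cite{Ray} and by Galkin and Nagaraj \cite{GN}, and Li \cite{Li} treated centres of small dimension. Assuming Hartshorne's conjecture, Sarkar \cite{Sar} classified the cases where the base is a projective space.

\subsection{The principal results and structure of the paper}
We work over $\CC$. If the blow-up along $X$ is a projective bundle, we shall see that its general fibre is a linear space meeting $X$ in a hypersurface. The degree $k$ of this hypersurface is the \emph{secant index}.

\begin{theo}\label{A}
Let $X\subset\PP^N$ be smooth and connected, of codimension at least two. Suppose that the blow-up of $\PP^N$ along $X$ is the projectivization of a vector bundle of rank $r\ge2$ over a variety $Y$ of positive dimension. Then $X$ appears in the following table. Conversely, every entry occurs.
\end{theo}

\begin{center}
\begin{tabular}{|c|l|c|c|l|}\hline
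$k$ & $X$ & $N$ & $r$ & $Y$ (for general $X$)\\ \hline
1 & linear space $\PP^{n}$ & $N$ & $n+2$ & $\PP^{N-n-1}$\\ \hline
2 & twisted cubic; cubic scroll & $3;4$ & $2;3$ & $\PP^2$\\
2 & $\PP^1\times\PP^m$, $m\ge2$ & $2m+1$ & 4 & $G(2,m+1)$\\
2 & $G(2,5)\cap\PP^{n+3}$, $3\le n\le6$ & $n+3$ & $n$ & $\PP^4$\\
2 & spinor tenfold & 15 & 8 & quadric $Q^8$\\ \hline
3 & $\overline X_a$, $a=1,2,4,8$ & $3a+1$ & 2 & $Y_a$\\
3 & Bordiga scroll, of degree 6 & 5 & 3 & $\PP^3$\\ \hline
4 & Palatini scroll, of degree 7 & 5 & 2 & $G(2,6)\cap\PP^{10}$\\
4 & scroll of degree 9 over a K3 surface & 5 & 2 & Pfaffian cubic fourfold\\
4 & Peskine sixfold & 9 & 2 & an eightfold in $G(2,10)$\\ \hline
\end{tabular}
\end{center}

\medskip
The three scrolls with $k\ge3$ are threefolds. A Peskine sixfold is a smooth locus $\{z\in\PP^9,\ {\rm rank}\,\omega(z,\cdot,\cdot)\le 6\}$ of dimension six, where $\omega$ is an alternating $3$-form on $\CC^{10}$; see \cite{DFMR}.

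\begin{coro}[Peskine's conjecture]\label{C}
An irreducible Cohen--Macaulay congruence of lines of order one with smooth fundamental scheme is one of the following: the lines through a point, the lines joining two complementary linear spaces, a variety of reductions $Y_a$, or the $4$-secant lines to a Palatini scroll or to a Peskine sixfold.
\end{coro}

For lines, the bound on $k$ holds without any assumption on the blow-up. A $k$-secant line is a line not contained in $X$ which meets it in length at least $k$. One says that $X$ has \emph{one apparent $k$-tuple point} if exactly one such line passes through the general point of $\PP^N$.

\begin{theo}\label{B}
For $k\ge5$, no smooth connected variety of codimension at least two in $\PP^N$ has one apparent $k$-tuple point.
\end{theo}

The table shows that this bound is sharp. For $k\le4$ there are varieties with one apparent $k$-tuple point whose blow-up is not a $\PP^1$-bundle, such as the Bordiga surface, and we do not classify them.

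In Section 2 we compare the two descriptions of the cohomology and of the tangent bundle of the blow-up, in the spirit of Ein and Shepherd-Barron \cite{ESB}. In Section 3 we prove that $k\le4$. The point is that the Chern roots of the normal bundle are algebraic integers, whose absolute values are constrained by the bundle structure. Arithmetic restrictions of this kind were used for rank two bundles on Fano manifolds by Mu\~noz, Occhetta and Sol\'a Conde \cite{MOS}. Section 4 completes the classification. In Section 5 we show that a variety as in Theorem \ref{B} would have a $\PP^1$-bundle as its blow-up; this starts from a count of multisecant lines of the type introduced by Ran \cite{Ran}.

\section{Two structures on one variety}

\subsection{Numerical invariants}
Let $X\subset\PP^N=\PP(V)$ be as in Theorem \ref{A}, of dimension $n$, codimension $a+1$ and degree $d$, with normal bundle $\cN$. Let $\sigma:Z\to\PP^N$ be the blow-up, $j:E\hookrightarrow Z$ the exceptional divisor, and $H$ the hyperplane class. Let $\pi:Z=\PP(W)\to Y$ be the bundle of lines in $W$. The variety $Y$ is smooth, and $\Pic Y$ is generated by an ample class $L$. We omit pull-backs from the notation.

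\begin{lemm}\label{basic}
After twisting $W$, we have $H=\cO_{\PP(W)}(1)$ and $W\subset V\otimes\cO_Y$. There are integers $k\ge1$ and $q\ge0$ with $E=kH-L$ and $c_1(W^*)=qL$. Moreover
$$\dim Y=ka,\qquad N=r-1+ka,\qquad n=r-2+(k-1)a,\qquad -K_Y=(a+q)L.$$
\end{lemm}

\begin{proof}
Write $H=u\,\cO(1)+vL$, where $u\ge0$ since $H$ is nef. As $L^N=0$, the integer $u$ divides $H^N=1$. This gives the first assertion. Both $(H,E)$ and $(H,L)$ are bases of $\Pic Z$, so $E=kH\pm L$. On a line contracted by $\sigma$ we have $E=-1$ and $L\ge0$, which fixes the sign. Finally, compare $-K_Z=(N+1)H-aE$ with $-K_Z=-K_Y-qL+rH$.
\end{proof}

Thus the fibres of $\pi$ are linear spaces, and $L$ restricts to $\cO(1)$ on the fibres $\PP^a$ of $E\to X$. If $k=1$, then $X$ has dimension $r-2$ and contains a hyperplane of the general fibre, so it is linear. \emph{From now on $k\ge2$.} We record some consequences.

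\smallskip
(a) Since $L$ is nef, a line not in $X$ meets $X$ in length at most $k$, with equality exactly when its strict transform lies in a fibre of $\pi$. Hence a linear space not in $X$, which meets $X$ in a hypersurface of degree $k$, has dimension at most $r-1$. Since the $k$-secant lines fill $\PP^N$, the variety $X$ lies on no hypersurface of degree less than $k$.

(b) We have $H^i(\cI_X(t))=H^i(Z,L+(t-k)H)$.

(c) Let $s_i=\pi_*H^{r-1+i}$, so that $\sum s_i=c(W)^{-1}$. Then $L^is_{ka-i}=H^{N-i}(kH-E)^i$ equals $k^i$ for $i\le a$, and $k^{a+1}-d$ for $i=a+1$. If $c_1(\cN)=p_1H$, it equals $k^{a+2}-((a+2)k-p_1)d$ for $i=a+2$.

(d) By the Barth--Larsen theorem \cite{Lar}, $H^i(\PP^N,\ZZ)\to H^i(X,\ZZ)$ is an isomorphism for $i\le\nu$, where
$$\nu=2n-N=r-3+(k-2)a.$$

(e) By the blow-up formula, the monomials of degree $l\le a$ in $H$ and $L$ are linearly independent in $H^{2l}(Z,\QQ)$. In degree $a+1$ we have the key formula \cite[6.7]{Ful}
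\begin{equation}\label{key}
dH^{a+1}=j_*\sum_{i=0}^a c_i(\cN)(-E)^{a-i}.
\end{equation}

\subsection{Chern characters}
Put $\Gamma=j_*c_1(\cN)$. If $b_2(X)=1$, write $c_1(\cN)=p_1H$, so that $\Gamma=p_1HE$. If also $b_4(X)=1$, write $2\,\ch_2(\cN)=p_2H^2$, and let
\begin{align*}
\alpha&=ka-3kp_2+3k^2p_1-ak^3,\\
\alpha'&=3q+3p_2-6kp_1+3ak^2,\\
\alpha''&=3p_1-3ak.
\end{align*}
Note that $\alpha+k\alpha'=k(a+3q-3kp_1+2ak^2)$ does not involve $p_2$.

\begin{lemm}\label{chern}
The class
\begin{equation}\label{two}
kaH^2+2qHL+(a+2)E^2-2\Gamma
\end{equation}
is pulled back from $Y$. If $b_2(X)=b_4(X)=1$, so is
\begin{equation}\label{three}
\alpha H^3+\alpha'H^2L+\alpha''HL^2-6\,\ch_2(W)H.
\end{equation}
\end{lemm}

\begin{proof}
The cokernel of $T_Z\to\sigma^*T_{\PP^N}$ is $j_*(\cN/\cO_E(E))$ \cite[15.4]{Ful}, while $T_{Z/Y}=W(H)/\cO$. By Riemann--Roch for $j$,
$$\ch\,T_Y=(N+1)e^H-j_*\Big(\frac{1-e^{-E}}{E}\,\ch\,\cN\Big)+e^E-1-\ch(W)e^H.$$
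Twice the term of degree two is \eqref{two}, and six times the term of degree three is \eqref{three}, up to classes from $Y$.
\end{proof}

\begin{coro}\label{num}
Suppose that $r\ge3$ and $b_2(X)=1$. Then
\begin{equation}\label{pq}
2p_1=(a+2)k+a,\qquad 2q=(a+2)k-a.
\end{equation}
Suppose moreover that $b_4(X)=1$. If $r=3$, then $q\alpha+\alpha'=0$. If $r\ge4$, then $a=6k/(k+1)$.
\end{coro}

\begin{proof}
The classes $1,H,\dots,H^{r-1}$ are a basis of $H^*(Z)$ over $H^*(Y)$. So the coefficients of $H^2$ and $HL$ in \eqref{two} vanish, which is \eqref{pq}. If $r=3$, then $H^3=qH^2L+\cdots$, and we take the coefficient of $H^2$ in \eqref{three}. If $r\ge4$, then $\alpha=\alpha'=0$, and by \eqref{pq} the equation $\alpha+k\alpha'=0$ reads $(k-1)((k+1)a-6k)=0$.
\end{proof}

\section{The secant index is at most four}

\begin{prop}\label{four}
We have $k\le4$, and $k=4$ implies $r=2$.
\end{prop}

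We argue by contradiction. In the cases to be excluded $\nu\ge2a$, so $c_i(\cN)=c_iH^i$ with $c_i\in\ZZ$ for $i\le a$. Put $c_{a+1}=d$. By \eqref{key}, and since $\dim X=n$, the following two polynomials of $R=\QQ[H,L]$ vanish in $H^*(Z,\QQ)$:
$$\rho=\sum_{i=0}^{a+1}c_iH^i(-E)^{a+1-i}=\prod_{i=0}^{a}(L-u_iH),\qquad f=H^{n+1}E.$$
The $u_i$ are the roots of a monic integer polynomial. They are not all zero, because $L^{a+1}\ne0$ on $Y$.

\subsection{The subring generated by the divisors}

\begin{lemm}\label{ring}
We have $r\le a+1$, and $c_r(W)$ is given, up to sign, by a polynomial $\gamma=H^r-qH^{r-1}L+\cdots\in R$. Let $R_0=\QQ[L,\gamma]$. Then $\rho\in R_0$, and $f=\sum_{i<r}f_iH^i$ with $f_i\in R_0$ and $f_i\in(\rho)$ for $i\ge1$.
\end{lemm}

\begin{proof}
If $r\ge a+2$, then $1,\dots,H^{a+1}$ are independent over $H^*(Y)$, and $\rho=0$ forces $L^{a+1}=0$. So $r\le a+1$.

For $i<r$ the blow-up formula gives $b_{2i}(Z)=i+1$. The bundle formula then gives $b_{2i}(Y)=1$, so $c_i(W)\in\QQ L^i$. The Grothendieck relation now provides $\gamma$.

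The polynomials $\rho$ and $f$ are coprime, since $c_0$ and $c_{a+1}$ are nonzero. Thus $R/(\rho,f)$ is a complete intersection, with socle in degree $a+n+1=N$. Since $H^N\ne0$, it injects into $H^*(Z,\QQ)$.

Now $R$ is free over $R_0$ with basis $1,\dots,H^{r-1}$, and $R_0$ maps to $H^*(Y,\QQ)$. So the components in this basis of an element of $(\rho,f)$ lie again in $(\rho,f)$. This ideal is zero in degrees at most $a$, and agrees with $(\rho)$ in degrees at most $n+1$. The last assertions follow.
\end{proof}

\subsection{Fibres of dimension at least two}
Suppose that $r\ge3$ and $k\ge4$. By \eqref{pq}, $q\ge(3a+8)/2>3r/2$.

Set $L=1$ and $H=t$, and let $t_0$ be a root of $\rho(t)=\prod(1-u_it)$. By Lemma \ref{ring}, the $r$ roots of $\gamma(t)=\gamma(t_0)$ are roots of $\rho$, and $f(t)=t^{n+1}(kt-1)$ takes the same value at all of them. Their sum is $q$, so one of them has modulus greater than $3/2$. Hence
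$$|f(t_0)|>\tfrac32\big(\tfrac32k-1\big)>k+1,$$
which forces $|t_0|>1$. So every nonzero $u_i$ has modulus less than one. But their product is a nonzero integer, a contradiction.

\subsection{Lines}
Suppose that $r=2$ and $k\ge5$. Put $x=H$, $y=qL-H$ and $m=kq-1$. By (c), $q\neq0$, since $s_{ka}$ and $s_{ka-1}$ are nonzero and $s_i$ is divisible by $c_1(W)$ for odd $i$. So $m\ge4$. The ring $R_0$ consists of the symmetric polynomials in $x,y$, and
$$q^{a+1}\rho=\prod(y-w_ix),\qquad qf=x^{n+1}(mx-y),$$
where the $w_i=qu_i-1$ are algebraic integers. By Lemma \ref{ring}, $(x-y)\rho$ divides $f(x,y)-f(y,x)$. That is,
$$(w-1)\prod_{i=0}^a(w-w_i)\quad\text{divides}\quad F(w)=w^{n+1}(mw-1)-(m-w).$$

The identity $|m-w|^2-|mw-1|^2=(m^2-1)(1-|w|^2)$ shows that all the roots of $F$ lie on the unit circle. By Kronecker's theorem, each $w=w_i$ is a root of unity. With $\zeta=w^{n+1}$, the equation $F(w)=0$ becomes
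$$m(\zeta w-1)=\zeta-w.$$
So all the conjugates of the algebraic integer $\zeta w-1$ have modulus at most $2/m<1$. Therefore $\zeta w=1$ and $\zeta=w$, whence $w=\pm1$. Neither $1$ nor $-1$ is a multiple root of $F$, so $a+1\le1$. This contradiction proves Proposition \ref{four}. \qed

\section{The classification}

We use the following known classifications.
\begin{itemize}
\item A smooth threefold in $\PP^5$ of degree $6$ which lies on no quadric is a Bordiga scroll. One of degree $7$ or $9$ which lies on no cubic is a Palatini scroll or a scroll over a K3 surface, respectively \cite{Oko,BSS}; see also \cite[\S7]{DP} and \cite{dP}.
\item A Fano manifold of dimension $e$ has index at most $e+1$. It is $\PP^e$ if the index is $e+1$, and a quadric if it is $e$ \cite{KO}.
\item Fano manifolds of Picard number one and index $e-1$ or $e-2$ are classified in \cite{Fuj} and \cite{Muk,Mel}. For $e>10$ they are weighted complete intersections. Those of index $e-1$ and degree $5$ are linear sections of $G(2,5)$, and those of index $e-2$ and genus $7$ are linear sections of the spinor tenfold.
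\end{itemize}

\subsection{$\PP^1$-bundles}

\begin{prop}\label{lines}
Let $r=2$. If $(k,q)=(2,2)$, then $X$ is a twisted cubic. If $(k,q)=(3,1)$, it is a projected Severi variety. If $(k,q)=(4,1)$, it is a Palatini scroll or a Peskine sixfold. If $(k,q)=(4,2)$, it is a scroll of degree $9$ over a K3 surface. No other pair with $k\ge2$ occurs.
\end{prop}

\begin{proof}
Let $c=c_2(W)$, so that $s_i=\sum_l(-1)^l\binom{i-l}{l}(qL)^{i-2l}c^l$. If $ka$ is odd, then $s_{ka}=1$ gives $q=1$. If $ka=2t$, then
$$k=Ls_{2t-1}=q\,(\pm t\,L^2c^{t-1}+q^2\cdot\text{integer}).$$
So $q$ divides $k$, and $q=k$ requires $t$ to be prime to $k$. Thus $q=1$ for $k=3$, and $q\in\{1,2\}$ for $k=2,4$.

We have $\pi_*H^2=qL$, $\pi_*(HE)=(kq-1)L$ and $\pi_*E^2=k(kq-2)L$. Applying $\pi_*$ to \eqref{two},
\begin{equation}\label{push}
2\pi_*\Gamma=\big((ka+2)q+(a+2)k(kq-2)\big)L.
\end{equation}
For $a=1$, formula \eqref{key} says that $\Gamma=E^2+dH^2$. Therefore
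\begin{equation}\label{deg}
d=\frac{k^2+k+2}{2}-\frac kq\qquad(a=1).
\end{equation}

\smallskip\noindent\emph{The case $k=2$.} Let $x\in X$ be general, with corresponding line $\hat x\subset V$, and let $\Lambda=\sigma^{-1}(x)=\PP(\cN_x)$. The inclusion $W/\hat x=\cO_\Lambda(-q)\subset V/\hat x$ defines a finite morphism $\varphi$ from $\Lambda$ to the space of lines through $x$.

The general fibre of $\pi$ is transverse to $E$. So the composite $\cO_\Lambda(-q)\to\cN_x$ is the tautological inclusion multiplied by a nonzero form $h$ of degree $q-1$. The preimage under $\varphi$ of the space $\PP^{a-1}$ of tangent lines at $x$ is $\{h=0\}$.

By (a), $X$ is not linear, and a general tangent line at $x$ is the image of a fibre of $\pi$. It therefore has exactly one preimage under $\varphi$. So $q=2$, and the map from the hyperplane $\{h=0\}$ to $\PP^{a-1}$ has degree $2^{a-1}=1$. Thus $a=1$, and $X$ is a twisted cubic by \eqref{deg}.

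\smallskip\noindent\emph{The case $k=3$.} As in \cite{Pes}, (b) gives $H^1(\cI_X(1))=H^0(Y,L\otimes\det W)=\CC$. So $X$ is an isomorphic projection of a nondegenerate $2a$-fold in $\PP^{3a+2}$. This is a Severi variety, and Zak's classification applies \cite{Zak}.

\smallskip\noindent\emph{The case $k=4$.} If $a=1$, then \eqref{deg} gives $d=7$ for $q=1$ and $d=9$ for $q=2$. Since $X$ lies on no cubic, we are done. If $a\ge2$, then $\nu=2a-1\ge3$, and \eqref{push} becomes
\begin{equation}\label{p4}
(4q-1)p_1=(10q-4)a+17q-8.
\end{equation}

Suppose that $a\ge3$, so that $b_4(X)=1$. Apply $\pi_*$ to \eqref{three}, using $\pi_*H^3=q^2L^2-c$ and $2\,\ch_2(W)=q^2L^2-2c$. By (e), the classes $L^2$ and $c=H(qL-H)$ are independent. Hence $\alpha=6$ and $q\alpha'+\alpha''+3q^2=0$. Eliminating $p_2$ gives
$$(33q-12)a-3(4q-1)p_1+6q^2-\tfrac32q=0.$$
With \eqref{p4} we get $a=\frac{35}2-2q-\frac8q$, which is not an integer.

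So $a=2$. Since $p_1$ is an integer, \eqref{p4} gives $q=1$ and $p_1=7$. Thus $X\subset\PP^9$ is a sixfold with $K_X=-3H$.

By (b), $H^1(\cI_X(t))$ is $H^0(Y,W)=0$ for $t=1$, is $\CC$ for $t=2$, and is zero for $t=3$. It vanishes for $t\ge4$ by the Kodaira theorem on $Z$. The ring $A=\bigoplus_tH^0(\cO_X(t))$ is Gorenstein with canonical module $A(-3)$. Its minimal resolution $F_\bullet$ over $S={\rm Sym}\,V^*$ therefore has length three, with $F_{3-i}=F_i^*(-7)$, and $F_0=S\oplus S(-2)$.

Since $X$ lies on no cubic, $F_1$ is generated in degrees at least three, and its part of degree three maps isomorphically to that of $S(-2)$. Then $F_2$ is generated in degrees at least four, and duality shows that the resolution is
$$0\to S(-7)\oplus S(-5)\to V\otimes S(-4)\to V^*\otimes S(-3)\to S\oplus S(-2).$$
Here the components from $S(-5)$ and to $S(-2)$ are the Euler maps. So the middle map is a trilinear form $\omega$ on $V$ with $\omega(z,z,\cdot)=\omega(z,\cdot,z)=0$, that is, an alternating form. Its rank is $8$ outside $X$. It is $6$ on $X$, where the Tor groups have dimensions $1,3,3,1$. Hence $X$ is a Peskine sixfold.
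\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Peskine \cite[\S\S3--4]{Pes} settles the cases of secant index at most three. In the other cases, he shows that the fundamental scheme is connected, that the universal line is its blow-up, and that the Pl\"ucker class is $kH-E$. So $r=2$ and $q=1$, and Proposition \ref{lines} applies.
\end{proof}

\subsection{Cubic hypersurfaces in the fibres}

\begin{prop}
If $k=3$ and $r\ge3$, then $X$ is a Bordiga scroll.
\end{prop}

\begin{proof}
Here $\nu=r-3+a$. Suppose first that $(a,r)=(1,3)$. Restricting \eqref{two} to a fibre $\PP^2$ gives $\Gamma\cdot\PP^2=15$. Since $\Gamma=E^2+dH^2$, we get $d=6$. As $X\subset\PP^5$ lies on no quadric, it is a Bordiga scroll.

In all other cases $\nu\ge2$, so $p_1=2a+3$ and $q=a+3$. Then $Y$ has dimension $3a$ and index $2a+3$, which excludes $a=1$. If $r\ge4$ and $\nu\ge4$, Corollary \ref{num} gives $a=9/2$, which is absurd. Three cases remain.

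\smallskip
Let $r=3$ and $a\ge4$. Then $p_2$ is an integer, and $q\alpha+\alpha'=0$ reads
$$(3a+8)p_2=10a^2+55a+66.$$
Nine times the right side equals $(3a+8)(30a+85)-86$. So $3a+8$ divides $86$, and $(a,p_1,p_2)=(26,55,96)$. But then $c_2(\cN)=\frac12(p_1^2-p_2)H^2$ is not integral.

\smallskip
Let $r=a=3$. Then $Y$ is a quadric of dimension nine, so $c_i(W)\in\QQ L^i$ for $i\le3$. The Grothendieck relation contradicts (e).

\smallskip
Let $a=2$ and $r\le4$. Then $Y=\PP^6$. Put $d=14+e$. By (c),
$$(s_1,\dots,s_5)=(5,\ 11-5e,\ 13-e,\ 9,\ 3).$$
Inverting, we find that the Chern classes of $W^*$ are
$$c_2=14+5e,\quad c_3=28+49e,\quad c_4=42+255e+25e^2,\quad c_5=42+927e+365e^2.$$
The last polynomial takes the values $546,-352,-520,42$ at $e=-3,-2,-1,0$, so it has no integer root. But $c_5=0$, since $r\le4$.
\end{proof}

\subsection{Quadrics in the fibres}

\begin{prop}
If $k=2$ and $r\ge3$, then $X$ is a cubic scroll in $\PP^4$, a Segre variety $\PP^1\times\PP^m$, a linear section of $G(2,5)$ of dimension at least three, or the spinor tenfold.
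\end{prop}

\begin{proof}
Here $n=a+r-2$ and $N=2n+3-r\le2n$. The general fibre of $E\to Y$ is a smooth quadric of dimension $r-2$. Pairs of points on these quadrics form a family of dimension $2n$, and a general pair determines its fibre. So two general points of $X$ lie on a smooth conic in $X$. By (a) and (b), $X$ is nondegenerate and linearly normal.

Ionescu and Russo \cite[Theorem 2.2]{IR} proved that such a variety either has $\Pic X=\ZZ H$, or is one of the following:
\begin{itemize}
\item the Veronese variety $v_2(\PP^n)$, or its projection from the span of $v_2(\PP^s)$ with $0\le s\le n-2$;
\item a Segre variety $\PP^u\times\PP^v$, or a hyperplane section of one with $u,v\ge2$.
\end{itemize}
In this list, the conditions that $N\le2n$ and that the secant lines fill $\PP^N$ leave only $\PP^1\times\PP^m$ and the scroll $\PP(\cO(1)^{n-1}\oplus\cO(2))\subset\PP^{2n}$ over $\PP^1$. The scroll has $r=3$. For $n\ge3$ it meets a $\PP^3$ in a quadric surface, against (a). So it is the cubic scroll.

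Assume now that $\Pic X=\ZZ H$. By \eqref{pq}, $a$ is even, $Y$ has index $3a/2+2$, and $X$ is Fano of index $i=a/2+r-2$. We claim that $a\le4$. For $r\ge7$ we have $\nu\ge4$, and this follows from Corollary \ref{num}. So let $r\le6$.

Let $x\in X$ be general, $\Lambda=\sigma^{-1}(x)=\PP^a$, and $U=W|_\Lambda/\hat x$, a bundle of rank $r-1$. Regard its Chern classes $c_l$ and its Segre classes $s'_l$ as integers. We first show that
\begin{equation}\label{segre}
s'_{a-l}=d-2^l\qquad\text{for }0\le l\le a/2.
\end{equation}
A general point of $\PP(U)$ is a secant line through $x$, so $\PP(U)$ is birational to $X$. Under this identification, the map $\PP(U)\to\PP(V/\hat x)$ is the projection from $x$, and $\PP(U)\to\Lambda$ is the projection from the tangent space at $x$. On the blow-up of $X$ at $x$, with exceptional divisor $E_x$, these maps are given by $H-E_x$, which is free, and by a subsystem of $|H-2E_x|$.

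By (a), a tangent line at $x$ which meets $X$ in length at least three lies in $X$. So the base locus of the second system lies in the strict transform of the cone of lines of $X$ through $x$. These lines are free, so the cone has dimension at most $i-1=n-a/2-1$. For $l\le a/2$, a general intersection of $n-l$ members of the first system avoids it. Hence $s'_{a-l}=(H-E_x)^{n-l}(H-2E_x)^l=d-2^l$, which is \eqref{segre}.

Suppose that $c_l=0$ for all $l\ge a/2$. The relation $c(U)s(U)=1$ in degrees $a$ and $a-1$ then gives
$$\sum_l c_l(d-2^l)=\sum_l c_l(d-2^{l+1})=0.$$
So $\sum c_l2^l=0$, which is absurd since $c_0=1$. We conclude that $a/2\le r-1$. Thus $a\le4$ if $r=3$, and $a\le 10$ in all cases.

If $a=10$, then $r=6$ and $n=14$. The lines through $x$ contained in the quadrics form a nonempty subset of $\PP(U)$ of codimension at most two, hence of dimension at least $12$. The lines of $X$ through $x$ form a family of dimension $i-2=7$. So one of them lies in all the fibres over a subvariety of $\Lambda$ of dimension at least five. There $U$ has a trivial line subbundle, so $c_5=0$. The previous argument gives a contradiction.

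If $a=6$ or $8$, then $r\ge4$, and $Y$ has dimension $12$ and index $11$, or dimension $16$ and index $14$. It is a weighted complete intersection, so $b_4(Y)=b_6(Y)=1$. The two formulas for $b_6(Z)$ give $4=3+b_4(X)$. Corollary \ref{num} then yields $a=4$. This contradiction proves the claim.

If $a=2$, then $X$ has index $n-1$ and codimension three, so it is a linear section of $G(2,5)$, of dimension $r\ge3$. If $a=4$, then $X$ has index $n-2$ and codimension five, so it is a linear section of the spinor tenfold, of dimension $r+2\ge5$.

It remains to exclude proper sections of the spinor tenfold. Each isotropic vector of $\CC^{10}$ defines a $\PP^7\subset\PP^{15}$ which meets the tenfold in a quadric. Every half-spinor is annihilated by a nonzero isotropic vector, so every hyperplane contains one of these spaces. The span of a proper section $X$ therefore contains a linear space of dimension at least $r$ which either meets $X$ in a quadric, or lies in $X$. The first alternative contradicts (a). In the second, $X$ contains a linear space of codimension two. But $H^4(X,\ZZ)=\ZZ H^2$ by the Lefschetz theorem, and $d=12$.
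\end{proof}

\subsection{Existence}
To finish the proof of Theorem \ref{A}, we recall why the entries of the table occur.

For a linear space, $\pi$ is the projection from it. For $\PP^1\times\PP^m$, it sends a $2\times(m+1)$ matrix to its row space. For $m=2$ the base is a surface, so one or two general hyperplanes meet all the fibres properly; this gives the cubic scroll and the twisted cubic.

The quadrics through $G(2,5)$ and through the spinor tenfold define bundles with fibres $\PP^5$ and $\PP^7$; see \cite{ESB}. A smooth linear section of $G(2,5)$ of dimension at least three contains no divisor of degree at most two, so its span meets all the fibres properly.

For a general Bordiga scroll, $\pi$ sends a point to the kernel of the defining $3\times4$ matrix of linear forms. The projected Severi varieties are treated in \cite{IM}, and the three varieties with $k=4$ in \cite[\S\S3--4]{Pes}. \qed

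\section{Varieties with one apparent $k$-tuple point}

We now prove Theorem \ref{B}. Let $X\subset\PP^N$ be smooth and connected, of dimension $n$ and codimension $a+1\ge2$, with one apparent $k$-tuple point, $k\ge5$. We keep the notations $Z,\sigma,E,\cN$, but we no longer assume that $Z$ is a projective bundle. We shall prove that it is one.

\subsection{The general $k$-secant line}
Let $M_i(z)$ be the scheme of length $i$ subschemes of $X$ contained in a line through $z$. For general $z$, Gruson and Peskine \cite{GP} proved that $M_i(z)$ is empty or smooth of pure dimension $N-1-ia$, and that the nonreduced subschemes form a subset of smaller dimension.

Hence $N-1=ka$, and the $k$-secant line $\ell=\ell_z$ meets $X$ in exactly $k$ reduced points $x_1,\dots,x_k$. Let $T_i\subset V/\hat\ell$ be the image of the affine tangent space to $X$ at $x_i$. It has codimension $a$, and $\bigcap T_i=0$ since $M_k(z)$ is reduced. So $V/\hat\ell=\bigoplus A_i$, where $A_i=\bigcap_{l\ne i}T_l$ has dimension $a$.

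Let $Y\subset G(2,V)$ be the closure of the family of the lines $\ell_z$. Its tangent space at $\ell$ consists of the linear maps $\hat\ell\to V/\hat\ell$ which send each $x_i$ into $T_i$. Those with image in $A_i$ which kill $x_i$ form a subspace $B_i$, and
\begin{equation}\label{split}
T_\ell Y=B_1\oplus\cdots\oplus B_k.
\end{equation}
Near $\ell$, the map $\ell\mapsto x_i$ is a submersion to $X$, and $B_i$ is the kernel of its differential. In particular $x_i$ is a general point of $X$.

\begin{lemm}\label{spaces}
For each $i$ there is a linear space $\Pi_i\supset\ell$ of dimension $a+1$, and a reduced hypersurface $F_i\subset\Pi_i$ of degree $k-1$, such that $F_i\subset X$ and $F_i\cap\ell=\{x_l,\ l\ne i\}$.
\end{lemm}

\begin{proof}
The scheme $M=M_{k-1}(z)$ is smooth and projective of dimension $a$. Let $\tau:P_M\to\PP^N$ be the universal line over $M$, and $D\subset P_M$ the universal subscheme. The section defined by $z$ is disjoint from $D$, so $D\sim(k-1)H$. The scheme $\tau^{-1}(X)$ is the disjoint union of $D$ and of $k$ reduced points, one for each $x_i$.

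Since $2n-N=(k-2)a-1\ge2a$, we have $c_i(\cN)=c_iH^i$ with $c_i\in\ZZ$ for $i\le a$. Put $c_{a+1}=\deg X$. Computing $\tau^*[X]$ by the excess intersection formula \cite[6.1]{Ful}, we get
$$k=\sum_{i=0}^{a+1}c_iH^i(-D)^{a+1-i}=\Big(\sum_{i=0}^{a+1} c_i(1-k)^{a+1-i}\Big)H^{a+1}.$$
Here $H^{a+1}$ is the degree of the image cycle of $M$ in the space $\PP^{N-1}$ of lines through $z$. So this degree divides $k$.

On the other hand, the cycle has $k$ smooth branches at $\ell$, with tangent spaces $A_1,\dots,A_k$. Its multiplicity at $\ell$ therefore equals its degree, and it is a cone with vertex $\ell$. A smooth branch of a cone at its vertex is linear, so the cycle is the sum of $k$ linear spaces. Let $\Pi_i$ be the cone over the $i$-th one, with vertex $z$, and let $F_i$ be the image of the corresponding part of $D$.
\end{proof}

\subsection{The Pl\"ucker map}
Write the rational map $\phi:z\mapsto\ell_z$ in Pl\"ucker coordinates, by forms $\phi_\alpha$ without common factor. Let $\mathcal B$ be the scheme they define.

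\begin{lemm}\label{plucker}
The scheme $\mathcal B$ contains $X$. It meets the general line $\ell$ only at the points $x_i$, and it coincides with $X$ near them.
\end{lemm}

\begin{proof}
Let $(\Pi,F,x)=(\Pi_i,F_i,x_i)$. Every line in $\Pi$ through $x$ meets $X$ in length at least $k$. So on $\Pi$ the map $\phi$ is the projection from $x$, and the general point of $\Pi$ gives rise to the same triple. Hence these triples form a family of dimension $N-a-1=n$, whose total space is generically finite over $\PP^N$.

On the general space $\Pi$, the Jacobian of the map from this total space to $\PP^N$ is a determinant of size $n=(k-1)a$ in linear forms. The divisor swept out by the hypersurfaces $F$ is mapped into $X$, so the differential has corank at least $a$ along it. The Jacobian thus vanishes to order at least $a$ along $F$, and by degree it vanishes nowhere else. The map is therefore a local isomorphism along $\Pi\setminus F$, and $\phi$ is regular on $\Pi\setminus(F\cup\{x\})$.

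It follows that $\phi|_\Pi(z)=h(z)\,z\wedge x$, for a form $h$ which vanishes only on $F$. In particular $h(x)\ne0$. So the $\phi_\alpha$ vanish at the general point $x$ of $X$, and their differentials there have rank at least $a+1$. The lemma follows.
\end{proof}

\subsection{The blow-up is a $\PP^1$-bundle}
Let $\pi:P\to Y$ be the universal line, and $\tau:P\to\PP^N$ the projection. Since $P$ is the closure of the graph of $\phi$, it is the blow-up of $\mathcal B$. Let $U\subset\PP^N$ be the open set where $\mathcal B=X$. Then $\Omega=\tau^{-1}(U)$ is identified with $\sigma^{-1}(U)\subset Z$. The set $Y^\circ=\pi(\Omega)$ is open and smooth.

\begin{lemm}\label{saturated}
We have $\Omega=\pi^{-1}(Y^\circ)$.
\end{lemm}

\begin{proof}
Put $P^\circ=\pi^{-1}(Y^\circ)$. Every fibre of $P^\circ\to Y^\circ$ meets $\Omega$, and by Lemma \ref{plucker} the general one lies in $\Omega$. So $P^\circ\setminus\Omega$ has codimension at least two.

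The Cartier divisor $\tau^{-1}(\mathcal B)\cap P^\circ$ is then the closure of $E\cap\Omega$. It is reduced, and it maps into $X$. Since $\cI_{\mathcal B}\subset\cI_X$, we get $\cI_X\cO_{P^\circ}=\cI_{\mathcal B}\cO_{P^\circ}$. So $\tau$ lifts to a birational morphism $P^\circ\to Z$. It is \'etale outside codimension two, hence everywhere, and so it is an open immersion.

Suppose that a point of $P^\circ$ lies over some $y\notin U$. Then $y\in X$, and $\tau^{-1}(y)\cap P^\circ$ is a nonempty open subset of $\PP(\cN_y)$. On this subset $\pi$ is injective, and it is given by the linear forms $d\phi_\alpha(y)$. These forms must therefore span $\cN_y^*$. By Nakayama's lemma $y\in U$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Lemma \ref{saturated}, both $\tau:\Omega\to U$ and $\pi:\Omega\to Y^\circ$ are proper. For a complete subset $C\subset Y^\circ$, put
$$C'=\pi\Big(\tau^{-1}\big(X\cap\tau(\pi^{-1}C)\big)\Big).$$
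This is the set of lines of $Y$ which meet a line of $C$ at a point of $X$. It is again a complete subset of $Y^\circ$.

Start from a general line $\ell$ and repeat this operation $k$ times. The result contains all the lines reached from $\ell$ by moving successively along the fibres of the $k$ submersions $\ell\mapsto x_i$. By \eqref{split}, these fill a neighbourhood of $\ell$ in $Y$. So $Y^\circ$ contains a dense complete subset, and $Y^\circ=Y$.

Thus $\Omega=P$ and $U=\PP^N$, so $Z$ is a $\PP^1$-bundle over $Y$ with secant index $k\ge5$. This contradicts Proposition \ref{four}.
\end{proof}

\begin{thebibliography}{DFMR}

\bibitem[BSS]{BSS} M. Beltrametti, M. Schneider, A. J. Sommese, \emph{Threefolds of degree 9 and 10 in $\PP^5$}, Math. Ann. 288 (1990).

\bibitem[DP]{DP} W. Decker, S. Popescu, \emph{On surfaces in $\PP^4$ and 3-folds in $\PP^5$}, arXiv:alg-geom/9402006.

\bibitem[dP]{dP} P. De Poi, \emph{Threefolds of $\PP^5$ with one apparent quadruple point}, arXiv:math/0207104.

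\bibitem[DFMR]{DFMR} P. De Poi, D. Faenzi, E. Mezzetti, K. Ranestad, \emph{Fano congruences of index 3 and alternating 3-forms}, arXiv:1606.04715.

\bibitem[ESB]{ESB} L. Ein, N. Shepherd-Barron, \emph{Some special Cremona transformations}, Amer. J. Math. 111 (1989).

\bibitem[Fuj]{Fuj} T. Fujita, \emph{Classification theories of polarized varieties}, Cambridge University Press, 1990.

\bibitem[Ful]{Ful} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[GN]{GN} S. Galkin, D. S. Nagaraj, \emph{Projective bundles and blow-ups of projective spaces}, arXiv:2006.12112.

\bibitem[GP]{GP} L. Gruson, C. Peskine, \emph{On the smooth locus of aligned Hilbert schemes, the $k$-secant lemma and the general projection theorem}, Duke Math. J. 162 (2013), 553--578.

\bibitem[IM]{IM} A. Iliev, L. Manivel, \emph{Severi varieties and their varieties of reductions}, J. reine angew. Math. 585 (2005), 93--139.

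\bibitem[IR]{IR} P. Ionescu, F. Russo, \emph{Conic-connected manifolds}, J. reine angew. Math. 644 (2010).

\bibitem[KO]{KO} S. Kobayashi, T. Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. 13 (1973).

\bibitem[Lar]{Lar} M. E. Larsen, \emph{On the topology of complex projective manifolds}, Invent. Math. 19 (1973).

\bibitem[Li]{Li} D. Li, \emph{Projective bundles and blowing ups}, C. R. Math. Acad. Sci. Paris 359 (2021).

\bibitem[Mel]{Mel} M. Mella, \emph{Existence of good divisors on Mukai varieties}, J. Algebraic Geom. 8 (1999).

\bibitem[Muk]{Muk} S. Mukai, \emph{Biregular classification of Fano 3-folds and Fano manifolds of coindex 3}, Proc. Nat. Acad. Sci. USA 86 (1989).

\bibitem[MOS]{MOS} R. Mu\~noz, G. Occhetta, L. E. Sol\'a Conde, \emph{On rank 2 vector bundles on Fano manifolds}, Kyoto J. Math. 54 (2014).

\bibitem[Oko]{Oko} C. Okonek, \emph{\"Uber 2-codimensionale Untermannigfaltigkeiten vom Grad 7 in $\PP^4$ und $\PP^5$}, Math. Z. 187 (1984).

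\bibitem[Pes]{Pes} C. Peskine, \emph{Order 1 congruences of lines with smooth fundamental scheme}, Rend. Istit. Mat. Univ. Trieste 47 (2015), arXiv:1601.03951.

\bibitem[Ran]{Ran} Z. Ran, \emph{On projective varieties of codimension 2}, Invent. Math. 73 (1983).

\bibitem[Ray]{Ray} N. Ray, \emph{Examples of blown up varieties having projective bundle structures}, Proc. Indian Acad. Sci. Math. Sci. 130 (2020).

\bibitem[Sar]{Sar} S. Sarkar, \emph{Smooth blow up structures on projective bundles}, arXiv:2412.00021.

\bibitem[Zak]{Zak} F. L. Zak, \emph{Tangents and secants of algebraic varieties}, Transl. Math. Monographs 127, AMS, 1993.

\end{thebibliography}

\end{document}
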